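\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Ot}{\tilde{\cal O}}
\newcommand{\Oh}{{\cal O}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{myclaim}{Property}

\newenvironment{proofof}[1]{\medskip\noindent\emph{Proof of #1. }\ignorespaces}{\hfill\qed\medskip\par}
\newenvironment{proofclaim}{\noindent{\em Proof.}}{\hfill$\diamond$\medskip}

\begin{document}

\title{Maintaining shortest cycles on fully dynamic weighted graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The {\em girth} of an edge-weighted undirected graph is the least weight of a cycle.
We study how fast it can be maintained while edges are inserted and deleted.
Our algorithms are deterministic, they accept arbitrary non negative real weights, and their amortized update times depend only on the number $n$ of vertices.
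\begin{itemize}
\item
On general graphs, for every $k \geq 1$, we maintain an $\Oh(k)$-approximation of the girth in time $\Ot(n^{1/k})$ per update.
In particular, we get an $\Oh(\log n)$-approximation in polylogarithmic time.
The deterministic dynamic distance oracles of Haeupler, Long and Saranurak ({\it FOCS'24}) lead to a factor $2^{{\rm poly}(k)}$ within the former time bound.
\item
On every class of graphs that excludes a fixed minor, we maintain the {\em exact} girth in {\em polylogarithmic} time per update.
The best published bound that we know of is $\Ot(n^{5/6})$, for plane graphs only (\L{}\k{a}cki and Sankowski, {\it ESA'11}).
By duality, we also maintain the exact minimum cut of a weighted plane graph in polylogarithmic time.
\end{itemize}
Both results come from one data structure.
It iterates the {\sc Hitting Set} method that Ducoffe ({\it ICALP'19}) used for approximating the girth of a static graph, in such a way that neither the errors nor the sizes compound from one level to the next.
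\end{abstract}

\section{Introduction}\label{sec:intro}

Finding a shortest cycle is one of the basic distance problems on graphs, and its static complexity is now rather well understood.
Ducoffe~\cite{Duc18} gave the first subquadratic-time approximations for weighted graphs.
Today, a $2k/3$-approximation can be computed in time $\Ot(m+n^{1+2/k})$~\cite{KRV26}, and on planar graphs the exact girth can be computed in time $\Oh(n\log\log n)$~\cite{LaS11}.

Much less is known when the graph is {\em fully dynamic}, that is, subject to insertions and deletions of edges.
The usual approach is to reduce the problem to dynamic distances~\cite{Kar21,LaS11}, and it inherits their limitations.
On general graphs, the deterministic distance oracles with update time $n^{1/k}$ have a stretch exponential in a power of $k$~\cite{HLS24}.
On planar graphs, exact distances require time $n^{1/2-o(1)}$ per operation under the Online Matrix-Vector conjecture~\cite{AbD16}.
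Yet the girth is a single number, and only the distances below this number matter to it.
So we ask:
\begin{center}\it
Can the girth be maintained at a cost per update close to the static cost per edge?
\end{center}
We show that it can, up to a constant in the approximation factor on general graphs, and with no loss of accuracy on minor-free graphs.

\subsection{Our contributions}

Our first result holds for all graphs.

\begin{theorem}\label{thm:general}
For every integer $k \geq 1$, an $\Oh(k)$-approximation of the girth of a fully dynamic graph with non negative edge-weights can be maintained deterministically in amortized time $\Ot(n^{1/k})$ per update.
\end{theorem}

This algorithm maintains an estimate of the girth, and it does not always provide a cycle.
Our second result gives both the exact value and a cycle.

\begin{theorem}\label{thm:minor-free}
There is an absolute constant $c$ such that the following holds for every proper minor-closed class.
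If a fully dynamic graph with non negative edge-weights stays in this class, then its girth can be maintained exactly and deterministically in amortized time $\Oh(\log^c n)$ per update.
A shortest cycle can be listed in time $\Oh(\log^c n)$, plus $\Oh(\log n)$ per edge of the cycle.
\end{theorem}

No embedding or decomposition of the graph is needed.
The hidden constant depends on the class.
Both it and the exponent $c$ are large, and we have not tried to optimize them.

\begin{corollary}\label{cor:mincut}
Consider a connected simple plane graph with non negative edge-weights, subject to insertions of edges inside faces and to deletions that keep it connected.
The weight of a global minimum cut can be maintained deterministically over $u$ updates in total time $\Ot(n+u)$.
\end{corollary}

Our starting point is the dichotomy behind the algorithms of~\cite{Duc18}.
One chooses a hitting set such that all the balls avoiding it are small.
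Then a short cycle is either inside a small ball, where a local search finds it, or it is caught from the hitting set.
We apply this dichotomy $\Oh(\log n)$ times.
Level $i$ of our data structure has a hitting set of about $2^i$ {\em terminals} and is rebuilt every $2^i$ updates.
It deals locally with the cycles that have at most two terminals.
It passes the other ones down to level $i-1$, in a subgraph made of short paths between terminals.

Hierarchies of this kind usually lose a factor at each level, in accuracy or in size.
Ours loses no accuracy because it keeps exact shortest paths.
For the sizes, we use two other ingredients of~\cite{Duc18}: the contraction of the shortest-path trees around a hitting set, and the fact that dense graphs have short cycles.
They show that, as long as the girth is large, the size of a level is bounded in terms of {\em its own} number of terminals, whatever the other levels look like.
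Conversely, if a level grows too large then it certifies that a short cycle will exist until its next rebuild, although we may not know any such cycle.
We then lower the range of distances that this level has to preserve.
As in~\cite{Duc18}, a polynomial-factor estimate removes the dependency on the weights.

\subsection{Related work}

\paragraph{Dynamic girth.}
\L{}\k{a}cki and Sankowski~\cite{LaS11} maintain the exact girth and minimum cut of a weighted plane graph in time $\Ot(n^{5/6})$ per update.
Karczmarz~\cite{Kar21} studied directed graphs.
For planar digraphs with weights in $[1,W]$ he obtained a $(1+\varepsilon)$-approximation in time $\Ot(n^{2/3}\log W/\varepsilon)$, by a reduction to dynamic distances.
The conditional lower bound for the girth of dynamic planar graphs in~\cite{AbD16} also concerns directed graphs.

\paragraph{Approximate distances.}
The reduction of~\cite{Kar21} adapts to approximate distance oracles on undirected graphs with polynomially bounded weights.
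It gives a deterministic $2^{{\rm poly}(k)}$-approximation in time $\Ot(n^{1/k})$ with~\cite{HLS24}, and an $n^{o(1)}$-approximation in time $n^{o(1)}$ with~\cite{KMP24}.
On planar graphs, it gives a $(1+\varepsilon)$-approximation in time $n^{o(1)}$ with~\cite{FGPP24}.
See~\cite{FGMPP26} for all-pairs minimum cuts in dynamic planar graphs.

\paragraph{Random filtering.}
Yablon~\cite{Yab26} recently estimated the girth of a static graph by keeping each edge with a probability exponentially small in its weight, and testing whether a cycle remains.
Running this test with a dynamic connectivity structure gives a {\em randomized} counterpart of Theorem~\ref{thm:general} for polynomially bounded weights, provided that the updates do not depend on the previous answers.
What is new in Theorem~\ref{thm:general} is thus the determinism, which allows for arbitrary updates.

\paragraph{Techniques.}
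The methods of~\cite{Duc18} themselves build on~\cite{LiL09,ThZ05}.
Periodically rebuilt hierarchies of vertex sparsifiers are standard, see~\cite{CGHPS20,FGNS23}.
Section~\ref{sec:minor} borrows the idea of closing a set of terminals from~\cite{DDF16}, a greedy marking of trees from~\cite{KLP16}, and the sampling argument of~\cite{ClS89}.

\subsection{Organization of the paper}

In Section~\ref{sec:prelim} we define {\em thin} classes of graphs.
Section~\ref{sec:ds} presents our data structure, which works on any thin class.
We apply it to general graphs in Section~\ref{sec:general}, and to minor-free graphs in Section~\ref{sec:minor}.
Some open questions are listed in Section~\ref{sec:ccl}.

\section{Preliminaries}\label{sec:prelim}

The dynamic graph $G=(V,E,w)$ is simple.
It has a fixed set of $n \geq 3$ vertices and initially no edges, and we allow $\Ot(n)$ time for initialization.
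Its girth is $g(G)$, with $g(G)=\infty$ for a forest.
An $\alpha$-approximation is a number between $g(G)$ and $\alpha g(G)$.
Logarithms are in base two, and $\Ot$ hides factors polylogarithmic in $n$.

Weights are only added, compared and multiplied by rationals, at unit cost.
Hence a null weight can be replaced by a symbolic, sufficiently small $\varepsilon>0$, and we assume from now on that all weights are positive.
To break ties, we number the pairs of vertices and add $2^j\delta$ to the weight of the $j$th pair, for an even smaller $\delta>0$.
The words {\em lighter} and {\em lightest} refer to these perturbed weights.
So, of two distinct edge sets of equal weight, the lighter one is that which misses the highest-numbered edge of their symmetric difference.

For $A \subseteq V$, an {\em $A$-path} is a path with two distinct ends in $A$ and no internal vertex in $A$.
It is {\em optimal} if it is the lightest $A$-path between its ends.

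\begin{lemma}\label{lem:subpath}
Let $P$ be an optimal $A$-path of a graph $\Gamma$, let $\Gamma' \subseteq \Gamma$ and $A \subseteq A'$.
If a subpath $Q$ of $P$ is an $A'$-path of $\Gamma'$, then it is an optimal $A'$-path of $\Gamma'$.
\end{lemma}

\begin{proof}
Otherwise, replace $Q$ by a lighter $A'$-path.
We get a walk between the ends of $P$ with no internal vertex in $A$, and it contains an $A$-path lighter than $P$.
\end{proof}

We use two classical results.

\begin{theorem}[Moore bound, see~\cite{AHL02}]\label{thm:moore}
A simple graph with $t$ vertices and no cycle of at most $2k$ edges has at most $t^{1+1/k}+t$ edges.
\end{theorem}

\begin{theorem}[\cite{HLT01}]\label{thm:msf}
A minimum spanning forest of a fully dynamic graph can be maintained deterministically in amortized time $\Oh(\log^4 n)$ per update.
\end{theorem}

\subsection{Contracting shortest-path trees}

For a graph $U$ and $A \subseteq V$, consider the sets of edges of $U$ in which every vertex outside $A$ has even degree.
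They form a vector space over $\mathbb{F}_2$, whose dimension we denote by $\nu(U,A)$.
This number is monotone in both $U$ and $A$.
It drops by at most one if we remove an edge from $U$ or a vertex from $A$.
Also, $\nu(U,\emptyset)$ is the number of edges outside a spanning forest of $U$.

The following contraction is that of~\cite[Proposition 2]{Duc18}.
We only use it in the analysis.

\begin{lemma}\label{lem:contract}
Let $k \geq 1$ be an integer.
Suppose that $g(U) > 2k\ell$, and that every edge of $U$ is on a walk of weight at most $\ell$ with both ends in $A$.
Then $U$ has a simple minor $Q$ with at most $|A|$ vertices and no cycle of at most $2k$ edges, such that $\nu(U,A) \leq |E(Q)|$.
\end{lemma}

\begin{proof}
Partition the non isolated vertices of $U$ into shortest-path trees rooted in $A$, each vertex being attached to a closest root.
Let $F$ be this forest, and let $Q$ be the multigraph obtained by contracting its trees.
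An edge $uv \notin F$ satisfies $dist(A,u)+w(uv)+dist(v,A) \leq \ell$.
Hence a cycle of $Q$ with at most $2k$ edges, including a loop or two parallel edges, lifts to a closed walk of weight at most $2k\ell$.
This walk uses some edge exactly once, so it contains a cycle, which is impossible.

Every nonempty subset of $F$ has a leaf outside $A$, because each tree has only one root.
So an edge set that is even outside $A$ is determined by its edges not in $F$.
\end{proof}

Let $\gamma \geq 1/2$, and let $p,\kappa \geq 1$ be integers.
A class of weighted graphs on $V$, closed under deletion of edges, is {\em $(\gamma,p,\kappa)$-thin} if the following holds for every graph $\Gamma$ in the class, every $L>0$ with $g(\Gamma)>\gamma L$, and every $A \subseteq V$:
\begin{itemize}
\item[(T1)] the union $U$ of the $A$-paths of $\Gamma$ of weight at most $2L/p$ satisfies $\nu(U,A) \leq \kappa|A|$;
\item[(T2)] the union $U$ of the optimal $A$-paths of $\Gamma$ of weight at most $L$ satisfies $\nu(U,A) \leq \kappa|A|$.
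\end{itemize}
A forest satisfies both conditions even for $L=\infty$, since then $\nu(\Gamma,A) \leq |A|$.

\section{A dynamic hierarchy of hitting sets}\label{sec:ds}

The goal of this section is the following general statement.

\begin{proposition}\label{prop:main}
If $G$ stays in a $(\gamma,p,\kappa)$-thin class, then a $2\gamma$-approximation of its girth can be maintained deterministically in amortized time $(\kappa\log n)^{\Oh(p)}$ per update.
If $\gamma=1/2$, then a shortest cycle can be listed within the same time, plus $\Oh(\log n)$ per edge.
\end{proposition}

We fix the parameters
$$\lambda=\lceil 2\log n\rceil+1, \qquad K=30\kappa, \qquad M=6\kappa\lambda^3K, \qquad \sigma=20M, \qquad s=2\sigma^{2p+1}.$$

\subsection{The levels}

\paragraph{Epochs, phases and runs.}
We cut the sequence of successive graphs into {\em epochs}.
If the first graph of an epoch has $m$ edges, let $h \geq 0$ be the least integer with $2^h \geq m$.
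The epoch consists of $2^h$ graphs, and we use levels $0,\ldots,h$ during it.
Note that $h+1 \leq \lambda$.
For level $i$, the epoch is cut into {\em phases} of $2^i$ graphs, so that fewer than $2^i$ updates happen inside a phase.
A level is {\em reset} at the start of each of its phases, and possibly at other moments.
When a level is reset, so are all the levels below it.
A {\em run} is the period between two consecutive resets of a level.

\paragraph{Subgraphs.}
Level $i$ has a {\em threshold} $L_i \in (0,\infty]$, a set $V_i$ of {\em terminals}, and a subgraph $H_i$ that is a union of $V_i$-paths.
We set $L_{h+1}=\infty$, $V_{h+1}=V$ and $H_{h+1}=G$, and we always have
$$L_i \leq L_{i+1}, \qquad V_i \subseteq V_{i+1}, \qquad H_i \subseteq H_{i+1}.$$
A reset empties $V_i$ and $H_i$.
During a run, $L_i$ is constant and only three changes are possible: a terminal is added, a $V_i$-path is added to $H_i$, or an edge between two terminals is deleted.

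\paragraph{Compressed subgraphs.}
The {\em nodes} of level $i$ are the terminals and the vertices of degree at least three in $H_i$.
They cut $H_i$ into paths, called {\em links}.
Let $G_i$ be the weighted multigraph of the nodes and links.
It has no loops, since a link is a subpath of a $V_i$-path.
A node remains a node until the end of the run.
Every node of $G_i$ is a node of $G_{i+1}$, and every link of $G_i$ is a path of $G_{i+1}$.

We store each link of $G_i$ as a balanced tree on the links and internal nodes of $G_{i+1}$ that it contains, with back pointers.
The tree also gives the weight of the link and its highest-numbered edge.
Subdividing a link, and reporting this to the level below, takes time $\Oh(\log n)$.
To add a path of $G_{i+1}$ to $H_i$, we cut it at the vertices already in $H_i$, we turn the new pieces into links, and we subdivide the old links where needed.
This takes time $\Oh(\log n)$ per link of the path.
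Two sets of links of $G_{i+1}$ can be compared for lightness without expanding them, because links are edge-disjoint.

\paragraph{Small balls.}
Level $i$ works on the graph $G_{i+1}$.
For a node $v \notin V_i$ of $G_{i+1}$, let $B(v,\rho)$ be the set of nodes reachable from $v$ in $G_{i+1}-V_i$ by a path of weight at most $\rho$.
The {\em volume} of a set of nodes is the sum of their degrees in $G_{i+1}$.
The {\em balls of a link} $f$ of $G_{i+1}$ are the sets $B(v,L_i)$, for its ends $v \notin V_i$.
Let $\Lambda(f)$ consist of $f$ and of all the links incident to these balls.
The {\em record} of $f$ contains:
\begin{itemize}
\item the girth of $\Lambda(f)$;
\item for each end $x \in V_i$ of $f$ and each $y \in V_i\setminus\{x\}$, the lightest $V_i$-path of $G_{i+1}$ from $x$ to $y$ that starts with $f$, if it has weight at most $L_i$.
This path lies in $\Lambda(f)$. We call it a {\em candidate} for the ordered pair $(x,y)$.
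\end{itemize}
A link without a record is {\em dirty}.
New links are dirty, and so are all the links of $G_{i+1}$ when level $i$ is reset.
A node is {\em touched} when it joins $V_i$, or when a link of $G_{i+1}$ incident to it is created or subdivided.
We erase the record of $f$ as soon as $f$ is subdivided or deleted, or a node in one of its balls is touched.
As long as none of this happens, the balls of $f$, the graph $\Lambda(f)$ and the record do not change.
Here we use that an edge is deleted only when both of its ends are terminals.

The candidates for each pair are kept in a balanced tree, sorted by lightness.
A pair is {\em flagged} whenever this tree changes.
Its {\em value} is the total weight of its two lightest candidates, or $\infty$ if there are fewer than two.

\subsection{The update algorithm}

We keep a minimum spanning forest of $G$ by Theorem~\ref{thm:msf}, and the edges outside this forest in a balanced tree sorted by weight.
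Let $b_i$ be the weight of the $2^i$th of these edges in the first graph of the current phase of level $i$, or $\infty$ if there are fewer than $2^i$ of them.
Level $i$ is {\em idle} if it has no dirty link and no flagged pair, and $G_i$ has at most $M2^i$ links.

\medskip\noindent{\tt Update}$(e)$:
\begin{enumerate}
\item Discard the levels whose phase ends. If the epoch ends, recompute $h$.
\item Make both ends of $e$ terminals at all the remaining levels, from top to bottom.
Apply the update to $G$. If it is a deletion, remove $e$ from every $H_i$ that contains it.
\item From top to bottom, reset each level $i$ that starts a phase, with $L_i \gets \min\{L_{i+1},\, nb_i/(2\gamma)\}$.
\item While some level is not idle, let $i$ be the highest such level.
\begin{enumerate}
\item If $G_i$ has more than $M2^i$ links, call {\tt Overflow}$(i)$.
\item Otherwise, if level $i$ has a dirty link $f$, call {\tt Examine}$(i,f)$.
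\item Otherwise, unflag a pair and add its lightest candidate (if any) to $H_i$.
\end{enumerate}
\end{enumerate}

\noindent{\tt Examine}$(i,f)$:
\begin{enumerate}
\item For each end $v \notin V_i$ of $f$, grow $B(v,2L_i)$ with Dijkstra's algorithm.
Stop as soon as the volume of the extracted nodes exceeds $s$.
If no search is stopped, compute the record of $f$ and return.
\item Otherwise, let $T$ be the shortest-path tree of a stopped search.
Cut it into {\em pieces}: the maximal subtrees on which $\lfloor p\cdot dist(v,\cdot)/L_i\rfloor$ is constant.
Choose a piece $\Pi$ of volume more than $\sigma$.
Choose a {\em centroid} $c$ of $\Pi$, that is, a node such that every component of $\Pi-c$ has at most half the volume of $\Pi$.
\item If level $i$ has already made $K2^i$ promotions in this run, call {\tt Overflow}$(i)$.
Otherwise {\em promote} $c$: make it a terminal at the levels $h,h-1,\ldots,i$.
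\end{enumerate}

\noindent{\tt Overflow}$(i)$:
Halve $L_i$, set $L_j \gets \min\{L_j,L_i\}$ for all $j<i$, and reset the levels $i,\ldots,0$.

\medskip
The piece $\Pi$ exists.
Indeed, a path from the root of $T$ meets at most $2p+1$ pieces, and the number of child pieces of a piece is at most its volume.
If all pieces had volume at most $\sigma$, then $T$ would have volume at most $\sigma+\cdots+\sigma^{2p+1} \leq s$.
Note also that every path in $\Pi$ has weight at most $2L_i/p$.

When all the levels are idle, let $\hat g$ be the minimum of the girths stored in the records, the values of the pairs, and the girth of $G_0$.
We compute the last one from scratch.
{\em We output $\hat g$ if $\hat g \leq L_0$, and $2\gamma L_0$ otherwise.}

\subsection{Finding a cycle below the threshold}

\begin{lemma}\label{lem:paths}
Every path added to $H_i$ is, at that moment, an optimal $V_i$-path of $G$ of weight at most $L_i$.
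When the levels $i,\ldots,h$ are idle, $H_i$ contains all such paths.
\end{lemma}

\begin{proof}
We use downward induction, the second statement being trivial for $i=h+1$.
Assume that the levels above $i$ are idle and that level $i$ has no dirty link.
Let $P$ be an optimal $V_i$-path of $G$ from $x$ to $y$, of weight at most $L_i$.
By Lemma~\ref{lem:subpath}, $V_{i+1}$ cuts $P$ into optimal $V_{i+1}$-paths, and these have weight at most $L_{i+1}$.
So $P \subseteq H_{i+1}$, and $P$ is the lightest candidate for $(x,y)$.
Conversely, if a pair has a candidate then such a path $P$ exists.
This proves the first statement.

If moreover $(x,y)$ is not flagged, then its candidates have not changed since it was last unflagged, and $P$ was added to $H_i$ at that time.
No edge of $P$ has been deleted since, as this would have erased the candidate.
\end{proof}

\begin{lemma}\label{lem:value}
We have $\hat g \geq g(G)$, with equality if $g(G) \leq L_0$.
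\end{lemma}

\begin{proof}
Two candidates for the same pair are distinct paths with the same ends, so their union contains a cycle.
This gives $\hat g \geq g(G)$.

Let $C$ be the lightest cycle of $G$, and assume $w(C) \leq L_0$.
If $C \subseteq H_0$ we are done.
Otherwise, let $i$ be such that $C \subseteq H_{i+1}$ and $C \not\subseteq H_i$.
Then $C$ is a cycle of $G_{i+1}$, and there are three cases.
\begin{itemize}
\item {\em $C$ has at most one vertex in $V_i$.}
As $G_{i+1}$ has no loops, $C$ has a node $v \notin V_i$.
All the nodes of $C$ outside $V_i$ are in $B(v,L_i)$.
So $C \subseteq \Lambda(f)$ for any link $f$ at $v$, and $\hat g \leq w(C)$.
\item {\em $C$ has exactly two vertices $x,y$ in $V_i$.}
Then $C$ consists of two $V_i$-paths that leave $x$ by different links.
So the value of $(x,y)$ is at most $w(C)$.
\item {\em $C$ has at least three vertices in $V_i$.}
They cut $C$ into $V_i$-paths.
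If one of these is not optimal, replace it by a lighter one with the same ends.
The new closed walk visits any other terminal of $C$ exactly once, by two distinct edges.
So it contains a cycle lighter than $C$, which is impossible.
Hence all these paths are optimal, and $C \subseteq H_i$ by Lemma~\ref{lem:paths}.
This case therefore does not occur. \qedhere
\end{itemize}
\end{proof}

\subsection{An overflow certifies a short cycle}

The next lemma is the core of the analysis.
Its conclusion survives the removal of any small set of edges, and so it stays valid for the rest of the phase.

\begin{lemma}\label{lem:overflow}
Suppose that level $i$ overflows with threshold $L$, and that up to this moment no phase has had more than $\lambda^2$ runs.
Let $Y$ be a set of at most $2^{i+1}$ pairs of vertices, containing all the pairs updated so far inside the current phase of level $i$.
Let $\Gamma$ be the first graph of this phase, minus $Y$.
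Then $\Gamma$ has a cycle of weight at most $\gamma L$.
\end{lemma}

\begin{proof}
Suppose it has none. Then $\Gamma$ satisfies (T1) and (T2) for $L$.
Put $\tau=2^i$, and let $V(Y)$ be the set of the at most $4\tau$ ends of the pairs in $Y$.
At every moment of the phase so far, $\Gamma$ equals $G$ minus $Y$.
We rule out the two causes of an overflow.

\begin{myclaim}\label{claim:promotions}
Level $i$ has chosen at most $K\tau$ centroids in this run.
\end{myclaim}

\begin{proofclaim}
Let $c_1,\ldots,c_N$ be these centroids, in order, and let $\Pi_1,\ldots,\Pi_N$ be their pieces, seen as subtrees of $G$.
The tree $\Pi_a$ contains no terminal of its time, so it avoids $c_1,\ldots,c_{a-1}$.
Let $\mu(v)$ be the largest degree of $v$ in $G_{i+1}$ at these $N$ moments, or zero if $v$ is never a node.
At the last of them, $G_{i+1}$ has at most $2M\tau$ links.
Degrees decrease only through deletions.
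Hence $\sum_v \mu(v) \leq 4M\tau+2\tau \leq 5M\tau$.

Sample each vertex $v$ independently with probability $\min\{1,4\mu(v)/\sigma\}$, and let $A$ be the union of the sample with $V(Y)$.
Then $\mathbb{E}|A| \leq 5\tau$.
Call $a$ {\em good} if $c_a \in A$, or if $c_a$ is an internal vertex of an $A$-path $Q_a$ of $\Pi_a$.

Each $a$ is good with probability at least $1/3$.
Indeed, if $c_a$ carries a quarter of the volume of $\Pi_a$, then it is always sampled.
Otherwise, the components of $\Pi_a-c_a$ carry more than three quarters of this volume, and none carries more than a half.
So they can be split into two groups, each of volume more than $\sigma/4$.
Both groups contain a sampled vertex with probability at least $(1-1/e)^2>1/3$.

Now fix $A$, and consider the good indices $a$ with $c_a \notin A$.
Every edge of $Q_a$ has an end outside $V(Y)$, so $Q_a$ is an $A$-path of $\Gamma$, of weight at most $2L/p$.
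Moreover, $Q_a$ has an edge at $c_a$, and no later path $Q_{a'}$ has one.
These paths are thus linearly independent, and by (T1) there are at most $\kappa|A|$ of them.
So at most $|A|+\kappa|A| \leq 2\kappa|A|$ indices are good.
Taking expectations gives $N/3 \leq 10\kappa\tau$.
\end{proofclaim}

\begin{myclaim}\label{claim:links}
The graph $G_i$ has at most $M\tau$ links.
\end{myclaim}

\begin{proofclaim}
A terminal of level $i$ is either an end of an updated edge, or was promoted by a level $j \leq i$.
The current phase contains $2^{i-j}$ phases of level $j$.
Each has at most $\lambda^2$ runs, with at most $K2^j$ promotions per run.
Hence $A=V_i \cup V(Y)$ has size at most $(\lambda^3K+4)\tau$.

Let $e \notin Y$ be an edge of $H_i$.
It was added with a path which, by Lemma~\ref{lem:paths}, was optimal in a supergraph of $\Gamma$ for a subset of $A$, and had weight at most $L$.
Cut this path at the vertices of $A$.
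The part containing $e$ has no edge in $Y$, so it is an optimal $A$-path of $\Gamma$ by Lemma~\ref{lem:subpath}.
By (T2),
$$\nu(H_i,V_i) \leq \nu(H_i,A) \leq |Y|+\kappa|A| \leq \kappa(\lambda^3K+6)\tau \leq M\tau/3.$$
Let $G_i$ have $z$ links.
Its non terminal nodes have degree at least three, so there are at most $2z/3$ of them.
Each imposes one parity constraint on the unions of links.
Therefore $\nu(H_i,V_i) \geq z/3$, and $z \leq M\tau$.
\end{proofclaim}

By Properties~\ref{claim:promotions} and~\ref{claim:links}, level $i$ cannot overflow, a contradiction.
\end{proof}

\begin{corollary}\label{cor:runs}
No phase has more than $\lambda^2$ runs, and after each update $g(G) \leq 2\gamma L_0$.
\end{corollary}

\begin{proof}
We prove the first bound by induction on time.
As long as it holds, Lemma~\ref{lem:overflow} applies to every overflow.
Consider an overflow of level $i$ with threshold $L$.
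Put in $Y$ the updated pairs, and the first $2^i-1$ edges outside the minimum spanning forest at the start of the phase (all of them if there are fewer).
Every cycle of $\Gamma$ has an edge of weight at least $b_i$.
So $b_i$ is finite and $b_i \leq \gamma L$.
At the $j$th overflow of this level in the phase, we have $\gamma L \leq nb_i/2^j$.
Thus a level overflows at most $\log n$ times per phase.
A phase of level $i$ lies within a single phase of each higher level.
So it has at most $1+\lambda\log n \leq \lambda^2$ runs, and the bound is preserved.

For the second bound, $L_0$ is a minimum of terms that come from the current phases of the levels.
These terms are of two kinds.
\begin{itemize}
\item {\em A term $nb_i/(2\gamma)$.}
Assume $b_i$ is finite.
At the start of the phase, the edges of weight at most $b_i$ contain $2^i$ independent cycles, namely fundamental cycles of the minimum spanning forest.
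Fewer than $2^i$ edges have been deleted since, so these edges still contain a cycle.
Hence $g(G) \leq nb_i$.
\item {\em A term $L/2$, after an overflow of level $i$ with threshold $L$.}
Apply Lemma~\ref{lem:overflow} to that overflow, taking for $Y$ all the pairs updated inside the phase up to the present.
Then $\Gamma \subseteq G$, and so $g(G) \leq \gamma L$. \qedhere
\end{itemize}
\end{proof}

\subsection{Running time}

\begin{lemma}\label{lem:time}
A run of level $i$ takes time $2^i s^{\Oh(1)}$.
\end{lemma}

\begin{proof}
We let each node point to the records that have it in one of their balls.
We claim that a node $u$ points to at most $s$ records.
Consider the most recent one, with $u \in B(v,L_i)$.
When it was computed, $B(v,2L_i)$ had volume at most $s$.
Each of the other records already existed, with the same balls, and so its link had an end in $B(v,2L_i)$.
This proves the claim.

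The graph $G_{i+1}$ never has more than $M2^{i+1}+\Oh(s)$ links, because its size is checked after each operation that enlarges it.
Every creation or subdivision of a link increases the number of links by one, and fewer than $2^i$ links are deleted.
Also $|V_i| \leq M2^i$, as in the proof of Property~\ref{claim:links}.
So nodes are touched $\Oh(s2^i)$ times in the run, and links become dirty $\Oh(s^22^i)$ times.

Each call to {\tt Examine} cleans a link, makes one of at most $K2^i$ promotions, or ends the run.
It works on $\Oh(s)$ links, so it takes time $s^{\Oh(1)}$; recall that $\lambda \leq s$.
A record has $\Oh(s)$ candidates, each with $\Oh(s)$ links.
Inserting or erasing a candidate, and later handling the flag that this raises, also takes time $s^{\Oh(1)}$.
\end{proof}

\begin{proofof}{Proposition~\ref{prop:main}}
If $g(G) \leq L_0$, then we output $g(G)$ by Lemma~\ref{lem:value}.
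Otherwise $\hat g>L_0$ and we output $2\gamma L_0$, which lies between $g(G)$ and $2\gamma g(G)$ by Corollary~\ref{cor:runs}.
For $\gamma=1/2$, only the first case occurs.
The value $\hat g$ then comes with a set of $\Oh(s)$ links of a single level that contains a shortest cycle, unless $G$ is a forest.
We find this cycle and expand its links through the at most $\lambda$ levels above.

In an epoch, level $i$ has $2^{h-i}$ phases, each of at most $\lambda^2$ runs.
By Lemma~\ref{lem:time}, the epoch costs $2^hs^{\Oh(1)}$.
This also covers the minimum spanning forest, a balanced tree holding all the values that define $\hat g$, and the girth of $G_0$, which has at most $M$ links.
A complete epoch has $2^h$ updates.
For the last one, $2^h$ is at most one plus twice the number of earlier updates.
So the amortized time is $s^{\Oh(1)}=(\kappa\log n)^{\Oh(p)}$.
\end{proofof}

\section{Case of general graphs}\label{sec:general}

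\begin{proofof}{Theorem~\ref{thm:general}}
For every integer $t \geq 1$, the class of all weighted graphs on $V$ is $(4t,1,2\lceil n^{1/t}\rceil)$-thin.
Indeed, let $g(\Gamma)>4tL$, and let $U$ be any union of $A$-paths of weight at most $2L$.
By Lemma~\ref{lem:contract} with $\ell=2L$, and Theorem~\ref{thm:moore}, we have $\nu(U,A) \leq |A|^{1+1/t}+|A| \leq 2n^{1/t}|A|$.
This gives both (T1) and (T2).

By Proposition~\ref{prop:main}, we can maintain an $8t$-approximation in amortized time $\Oh((n^{1/t}\log n)^{c})$, for some absolute integer constant $c$.
It remains to take $t=ck$.
\end{proofof}

\section{An exact algorithm for minor-free graphs}\label{sec:minor}

Fix a proper minor-closed class.
By a theorem of Mader~\cite{Mad67}, there is an integer $\nabla \geq 1$ such that every simple graph of the class with $t$ vertices has at most $\nabla t$ edges.
All the graphs in this section belong to the class, and the constants depend on $\nabla$.

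For an exact algorithm we need $\gamma=1/2$.
The paths in (T2) may then be longer than the girth, and two terminals may be joined by arbitrarily many short paths.
This is why our data structure only keeps the optimal ones.
We first find a forest that these paths seldom leave.
Then we use a second hitting set in order to count them.
Nothing in Sections~\ref{sec:weight} and~\ref{sec:jumps} has to be computed, apart from the value of $\kappa$.

\subsection{Weight versus number of cycles}\label{sec:weight}

Set $\beta=16+32\nabla$.

\begin{lemma}\label{lem:weight}
If $g(U)>L/2$, then $\nu(U,\emptyset) \leq \beta\, w(U)/L$.
\end{lemma}

\begin{proof}
Remove the at most $16w(U)/L$ edges of weight more than $L/16$, and then the acyclic components.
In the remaining graph $U'$, let $A$ be a maximal set of vertices at pairwise distances more than $L/16$.
View the edges as line segments.
The balls of radius $L/32$ around the vertices of $A$ are disjoint.
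Each has total length at least $L/32$, because every component has weight more than $L/2$.
So $|A| \leq 32w(U)/L$.

Every edge of $U'$ is on a walk of weight at most $3L/16$ with both ends in $A$.
Lemma~\ref{lem:contract} with $k=1$ gives $\nu(U',\emptyset) \leq \nu(U',A) \leq \nabla|A|$.
\end{proof}

\subsection{Hitting the walks with few jumps}\label{sec:jumps}

Given a spanning forest $F$ of a graph $U$, we call {\em jumps} the edges of $U$ outside $F$.

\begin{lemma}\label{lem:hitting}
For every integer $q \geq 0$ there is a constant $c_q$ such that the following holds for all $U$, $F$ and $A$.
There is a set $S$ of at most $|A|/2$ vertices such that, in $U-S$, each vertex reaches at most $c_q$ vertices of $A$ by walks with at most $q$ jumps.
\end{lemma}

\begin{proof}
Fix $q$.
We build sets $\emptyset=S_{-1} \subseteq S_0 \subseteq \cdots \subseteq S_q$ and constants $0=d_{-1},d_0,\ldots,d_q$.
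Each step adds at most $|A|/(2q+2)$ vertices.
It ensures that, in $U-S_j$, each vertex reaches at most $d_j$ vertices of $A$ with at most $j$ jumps.

Consider step $j$.
By a {\em tree} we mean a component of $F-S_{j-1}$.
A tree {\em sees} $x \in A$ if its vertices reach $x$ in $U-S_{j-1}$ with at most $j-1$ jumps.
So a tree sees at most $d_{j-1}$ vertices.
For $j=0$, let $Z(u)=\{u\}\cap A$.
For $j \geq 1$, let $Z(u)$ be the set of all $x \in A$ that are not seen by the tree of $u$, but are reached from $u$ by a walk in $U-S_{j-1}$ that starts with a jump and has at most $j$ jumps.

Let $D$ be a constant to be chosen, and root the trees.
As long as possible, take a deepest vertex $v$ whose remaining subtree $\Pi$ satisfies $|\bigcup_{u \in \Pi}Z(u)| \geq D$.
Add $v$ to the set under construction, and remove $\Pi$.
In the end, the sets $Z(u)$ cover fewer than $D$ vertices over each component of $F-S_j$.
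So we can take $d_j=d_{j-1}+D$.
It remains to bound the number $N$ of removed subtrees, which are pairwise disjoint.
For $j=0$ we have $N \leq |A|/D$, and $D=2q+2$ suffices.

Let $j \geq 1$.
For each removed subtree $\Pi$, fix $D$ vertices $x \in \bigcup_{u \in \Pi}Z(u)$, and for each of them a walk as in the definition of $Z$.
We call this walk a {\em leg}.
After its first jump, a leg visits at most $j$ trees.
All of them see $x$, so none of them contains $\Pi$.

Colour the trees red or blue uniformly at random, and sample each vertex of $A$ with probability $\pi=1/(2jd_{j-1})$, all independently.
A leg from $\Pi$ to $x$ {\em succeeds} if the tree of $\Pi$ is red, the trees visited after the first jump are blue, and $x$ is the only sampled vertex seen by these blue trees and is indeed sampled.
This has probability at least $2^{-(j+1)}\pi(1-\pi jd_{j-1})=2^{-(j+2)}\pi$.

For each sampled $x$, take the union of the blue trees on the successful legs to $x$.
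These unions are connected and pairwise disjoint.
They are also disjoint from the subtrees $\Pi$ that lie in red trees.
Contracting all these sets gives a minor of $U$ with a distinct edge for every successful leg.
Taking expectations,
$$2^{-(j+2)}\pi ND \leq \nabla(N+\pi|A|).$$
For $D=2^{j+4}\nabla(q+1)/\pi$, the left-hand side equals $4\nabla(q+1)N$.
Hence $N \leq |A|/(2q+2)$.
\end{proof}

\subsection{Counting the optimal paths}

\begin{proposition}\label{prop:thin}
The weighted graphs on $V$ in a fixed proper minor-closed class form a $(1/2,8,\kappa)$-thin class, for some $\kappa=\Oh(\log n)$.
\end{proposition}

\begin{proof}
Let $g(\Gamma)>L/2$ and $A \subseteq V$.
Condition (T1) follows from Lemma~\ref{lem:contract} with $k=1$ and $\ell=L/4$, as soon as $\kappa \geq \nabla$.
For (T2), let $\cal P$ be the set of the optimal $A$-paths of weight at most $L$, and let $U$ be their union.
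We bound $w(U)$ in three steps.

\paragraph{Step 1: choosing a forest.}
Assign each edge of $U$ to one path of $\cal P$ that contains it.
Let $\omega(P)$ be the total weight assigned to $P$, and give each edge the cost $\phi(e)=\sum_{P \ni e}\omega(P)$.
Let $F$ be a spanning forest of $U$ of maximum cost.
For $\theta>0$, let $U_\theta$ be formed by the edges of cost at least $\theta$.
Then $F \cap U_\theta$ is a spanning forest of $U_\theta$.
By Lemma~\ref{lem:weight}, $U_\theta$ contains at most $\beta w(U_\theta)/L$ jumps.
Integrating over $\theta$, we obtain
$$\sum_{P \in \cal P}\omega(P)\,|P \setminus F| = \sum_{e \notin F}\phi(e) \leq \frac{\beta}{L}\sum_{e}\phi(e)w(e) = \frac{\beta}{L}\sum_{P \in \cal P}\omega(P)w(P) \leq \beta\, w(U).$$
So the paths with more than $2\beta$ jumps are assigned at most half of the weight.
The set ${\cal P}'$ of the other paths has a union of weight at least $w(U)/2$.

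\paragraph{Step 2: closing the set of terminals.}
Let $A_0=A$, and let $A_{j+1}$ be the set given by Lemma~\ref{lem:hitting} for $U$, $F$, $A_j$ and $q=4\beta$.
At most $\log n+1$ of these sets are nonempty, and their union $A'$ has size at most $2|A|$.
For $v \notin A'$, let $R(v)$ be the set of all $x \in A'$ reached from $v$ by a walk of $U$ that has at most $4\beta$ jumps and meets $A'$ only at $x$.
If $j$ is the last index with $x \in A_j$, then this walk avoids $A_{j+1}$.
So each index $j$ accounts for at most $c_{4\beta}$ vertices, and
$$|R(v)| \leq \Delta := c_{4\beta}\lceil\log n+1\rceil.$$

\paragraph{Step 3: counting.}
Cut the paths of ${\cal P}'$ at the vertices of $A'$, and let $\cal Q$ be the set of the resulting subpaths.
By Lemma~\ref{lem:subpath} they are optimal $A'$-paths of $\Gamma$, so distinct members of $\cal Q$ have distinct pairs of ends.
For $Q \in \cal Q$, let $R_Q=R(v)$ for some internal vertex $v$ of $Q$, or $R_Q=\emptyset$ if $Q$ is a single edge.
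If $Q' \in \cal Q$ shares an internal vertex with $Q$, then both ends of $Q'$ are in $R_Q$.

Sample each vertex of $A'$ independently with probability $1/(2\Delta)$.
Keep $Q$ if both of its ends are sampled and no other vertex of $R_Q$ is.
This happens with probability at least $1/(8\Delta^2)$.
The paths that are kept are internally disjoint, so they define a simple minor of $U$ on the sampled vertices.
Taking expectations gives $|{\cal Q}|/(8\Delta^2) \leq \nabla|A'|/(2\Delta)$, and therefore $|{\cal Q}| \leq 8\nabla\Delta|A|$.

\medskip
By Step 1, $w(U) \leq 2L|{\cal Q}| \leq 16\nabla\Delta L|A|$.
Using Lemma~\ref{lem:weight} once more,
$$\nu(U,A) \leq |A|+\nu(U,\emptyset) \leq (1+16\beta\nabla\Delta)|A|.$$
So we can take $\kappa=1+16\beta\nabla\Delta$.
\end{proof}

Theorem~\ref{thm:minor-free} follows from Propositions~\ref{prop:main} and~\ref{prop:thin}.
The exponent of the logarithm is absolute because $p=8$ for every class.

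\subsection{Minimum cuts in plane graphs}

\begin{proofof}{Corollary~\ref{cor:mincut}}
The weight of a minimum cut of a connected plane graph is the girth of its dual multigraph, where loops and pairs of parallel edges count as cycles.
We represent the dual by a simple planar graph $G'$ with at most $9n$ vertices.
For each edge $e$, we create one vertex for each of its two sides, and we join them through a third vertex by two edges of weight $w(e)/2$.
For each face, we join the sides on its boundary into a path of null weight, following their cyclic order.
Contracting these paths gives a subdivision of the dual, so $G'$ has the same girth as the dual.

An insertion splits the cyclic order of a face in two, and a deletion merges two cyclic orders.
Either one changes $\Oh(1)$ edges of $G'$.
We find them in time $\Oh(\log n)$ by keeping each face in a balanced tree.
Doing the deletions in $G'$ before the insertions keeps it planar at all times.
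We build the initial $G'$ by $\Oh(n)$ insertions and apply Theorem~\ref{thm:minor-free}.
\end{proofof}

\section{Open problems}\label{sec:ccl}

Our bounds are amortized, because a single update may trigger many promotions.
Can they be made worst-case?
For general graphs, an overflow proves that a short cycle exists without exhibiting it, and we do not know how to maintain an explicit cycle within the bounds of Theorem~\ref{thm:general}.
The best constant in its approximation factor is also unknown.
Finally, it would be useful to bring the exponent in Theorem~\ref{thm:minor-free} down to a small number, at least for planar graphs.

\begin{thebibliography}{99}\small

\bibitem{AbD16}
A.~Abboud and S.~Dahlgaard.
Popular conjectures as a barrier for dynamic planar graph algorithms.
In {\em FOCS}, 2016.

\bibitem{AHL02}
N.~Alon, S.~Hoory, and N.~Linial.
The Moore bound for irregular graphs.
{\em Graphs and Combinatorics}, 18, 2002.

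\bibitem{CGHPS20}
L.~Chen, G.~Goranci, M.~Henzinger, R.~Peng, and T.~Saranurak.
Fast dynamic cuts, distances and effective resistances via vertex sparsifiers.
In {\em FOCS}, 2020.

\bibitem{ClS89}
K.~Clarkson and P.~Shor.
Applications of random sampling in computational geometry, II.
{\em Discrete \& Computational Geometry}, 4, 1989.

\bibitem{DDF16}
P.~G. Drange et al.
Kernelization and sparseness: the case of Dominating Set.
In {\em STACS}, 2016.

\bibitem{Duc18}
G.~Ducoffe.
Faster approximation algorithms for computing shortest cycles on weighted graphs.
arXiv preprint, October 2018. Also in {\em ICALP}, 2019.

\bibitem{FGMPP26}
A.~Filtser, G.~Goranci, A.~Momeni, N.~Patel, and M.~Probst Gutenberg.
Fully dynamic all-pairs min cuts on planar graphs via planar pattern emulators.
arXiv:2610.38730, 2026.

\bibitem{FGPP24}
A.~Filtser, G.~Goranci, N.~Patel, and M.~Probst Gutenberg.
Near-optimal $(1+\varepsilon)$-approximate fully-dynamic all-pairs shortest paths in planar graphs.
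In {\em FOCS}, 2024.

\bibitem{FGNS23}
S.~Forster, G.~Goranci, Y.~Nazari, and A.~Skarlatos.
Bootstrapping dynamic distance oracles.
In {\em ESA}, 2023.

\bibitem{HLS24}
B.~Haeupler, Y.~Long, and T.~Saranurak.
Dynamic deterministic constant-approximate distance oracles with $n^{\epsilon}$ worst-case update time.
In {\em FOCS}, 2024.

\bibitem{HLT01}
J.~Holm, K.~de~Lichtenberg, and M.~Thorup.
Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity.
{\em Journal of the ACM}, 48, 2001.

\bibitem{KRV26}
A.~Kadria, L.~Roditty, and V.~Vassilevska Williams.
Tighter bounds for weighted and unweighted shortest cycle approximation.
arXiv:2607.00938, 2026.

\bibitem{Kar21}
A.~Karczmarz.
Fully dynamic algorithms for minimum weight cycle and related problems.
In {\em ICALP}, 2021.

\bibitem{KLP16}
E.~J. Kim, A.~Langer, C.~Paul, F.~Reidl, P.~Rossmanith, I.~Sau, and S.~Sikdar.
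Linear kernels and single-exponential algorithms via protrusion decompositions.
{\em ACM Transactions on Algorithms}, 12, 2016.

\bibitem{KMP24}
R.~Kyng, S.~Meierhans, and M.~Probst Gutenberg.
A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications.
In {\em STOC}, 2024.

\bibitem{LaS11}
J.~\L{}\k{a}cki and P.~Sankowski.
Min-cuts and shortest cycles in planar graphs in $O(n\log\log n)$ time.
In {\em ESA}, 2011.

\bibitem{LiL09}
A.~Lingas and E.-M. Lundell.
Efficient approximation algorithms for shortest cycles in undirected graphs.
{\em Information Processing Letters}, 109, 2009.

\bibitem{Mad67}
W.~Mader.
Homomorphieeigenschaften und mittlere Kantendichte von Graphen.
{\em Mathematische Annalen}, 174, 1967.

\bibitem{ThZ05}
M.~Thorup and U.~Zwick.
Approximate distance oracles.
{\em Journal of the ACM}, 52, 2005.

\bibitem{Yab26}
E.~Yablon.
Approximating the girth of an undirected, weighted graph for larger approximation factors.
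arXiv:2610.23698, 2026.

\end{thebibliography}

\end{document}
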